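\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\eps{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\src}[1]{\{\!\!\{#1\}\!\!\}}

\title{Well-posedness of stochastic wave and plate equations with distributional drift in the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
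We consider the one-dimensional wave equation and the two-dimensional periodic plate equation, without damping, driven by additive space-time white noise. We show that they are strongly well posed, from every initial condition, for drifts in the Besov--H\"older space $\cC^\alpha$ with $\alpha>-1$. Precisely, pathwise uniqueness holds for bounded Borel drifts, and the solution map extends continuously to $\cC^\alpha$. The exponent $-1$ is critical for scaling, and we prove that continuity fails for $\alpha\le-1$. For the plate equation, uniqueness was previously known for $\alpha>2/3$. We also obtain pathwise uniqueness for the clamped plate with bounded Borel drift. The main tool is a correlation estimate for Picard iterates, proved by induction on frequencies.
\end{abstract}

\section{Introduction}

This paper is about strong well-posedness of the equations
\begin{equation}\label{eq}
\partial_t^2u+(-\Delta)^du=b(t,x,u)+\dot W,\qquad u(0)=u_0,\quad\partial_tu(0)=u_1,
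\end{equation}
in space dimension $d=1,2$, where $\dot W$ is space-time white noise. For $d=1$ this is the wave equation, which we take on $(0,\pi)$ with Dirichlet conditions. For $d=2$ it is the plate equation, which we take on the torus. The drift is only measurable in $(t,x)$, and in its last variable it belongs to $\cC^\alpha=B^\alpha_{\infty,\infty}(\R)$. Without noise, uniqueness can fail already for H\"older continuous drifts \cite[Section 3.3]{MP}.

Our main result, Theorem \ref{main}, says that \eqref{eq} is well posed for every $\alpha>-1$. Any two solutions $u^1,u^2$ with the same data and noise, and with bounded Borel drifts $b^1,b^2$, satisfy
\begin{equation}\label{stab}
\P\big(\tn{u^1-u^2}>e^{C\Theta^q}\|b^1-b^2\|_\alpha\big)\le C/\Theta,\qquad\Theta\ge1.
\end{equation}
Here $\tn\cdot$ is the supremum in time of the phase space norm, and the constants depend on the drifts only through their $\cC^\alpha$ norms. This gives pathwise uniqueness for bounded Borel drifts. For a distribution $b\in\cC^\alpha$ it gives a strong solution, which is the common limit of all approximations.

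The range is optimal. The rescaling $\ell^{-1}u(\ell t,\ell^{1/d}x)$ preserves the noise and multiplies the homogeneous $\cC^\alpha$ norm of the drift by $\ell^{1+\alpha}$. So $\alpha>-1$ is the whole subcritical range, and Proposition \ref{counter} shows that stability does fail for $\alpha\le-1$. For the clamped plate on a smooth domain we prove pathwise uniqueness with bounded Borel drift (Theorem \ref{clamped}).

Our starting point is the work of Masiero and Priola \cite{MP}. They proved pathwise uniqueness for an abstract class of wave equations, which contains the wave and plate equations, under H\"older continuity of order $\alpha>2/3$. Damped equations with H\"older drift are treated in \cite{AB,AMP}. These papers allow non-local drifts, whereas we use in an essential way that $b$ acts pointwise. We know of no improvement of the exponent $2/3$ for the undamped plate.

More is known in dimension one, for the Goursat problem driven by a Brownian sheet. Nualart and Tindel \cite{NT} treated monotone drifts, and Bogso, Dieye, Menoukeu Pamen and Proske \cite{BDMP} bounded Borel drifts. Singular drifts are reached in \cite{BHR,BMP}, but with fractional noises rougher than the Brownian sheet. For the heat equation, bounded drifts go back to Gy\"ongy and Pardoux \cite{GP}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} cover $\alpha>-1$ for that equation, whose scaling exponent is $-2$.

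We explain informally why one can go so far below $2/3$. The noise that enters during a time $\ell$ moves the solution by about $\ell$. An argument that conditions on the past at every scale sees only this effect, and the analogy with \cite{CG} suggests that it stops near $\alpha=1/2$. But \eqref{eq} has no dissipation, and the roughness created earlier keeps travelling. As a result, if $g$ oscillates at frequency $\mu$, then space-time averages of $g(u)$ have size about $\mu^{-2}$. This gain of two derivatives is just enough to make sense of $b'(u)$ when $\alpha>-1$. The difficulty is to prove it for the solution itself, because Girsanov densities are not controlled as $b$ approaches a distribution.

In Section 4 we introduce an operator norm on potentials which controls the linearized equation. It is a variant of the norms of Bourgain \cite{Bo}. Section 5 is the core of the paper. There we prove the gain $\mu^{-2}$ for all correlation functions of all Picard iterates (Theorem \ref{corr}). The proof is an induction on frequencies, which alternates Gaussian integration by parts with a finite tree expansion. The directions of integration by parts are controls of small energy, built in the Appendix. In Section 6 we pass from Picard iterates to solutions by an absorption argument, and we prove \eqref{stab}. Section 7 deals with the clamped plate.

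Several ideas come from work on stochastic differential equations. Moment bounds for products of oscillating functions of the noise are central in \cite{Da}. The use of Girsanov's theorem for convex combinations of two solutions is taken from \cite{Le}. Integration by parts along restarted nonlinear flows appears in \cite{DHL}.

\begin{remark}
When $b$ is not a bounded function, uniqueness in this paper means that all approximations have the same limit. This limit solves \eqref{eq} in the regularized sense used in \cite{ABLM}; see \eqref{reg}. We do not prove uniqueness among all regularized solutions. We also do not treat distributional drifts for the clamped plate, since the kernel bounds of the Appendix use the torus.
\end{remark}

\section{Notations and preliminary results}

We fix $T>0$ and write $p=(t,x)$ for space-time points. The norm of $L^r(\Omega)$ is $\|\cdot\|_r$. Except in Section 7 we assume the following.

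\begin{hypothesis}\label{hyp}
One of these two cases holds.
\begin{itemize}
\item[(W)] $d=1$, $D=(0,\pi)$, and $A$ is the square root of $-\partial_x^2$ with Dirichlet conditions.
\item[(P)] $d=2$, $D=\T^2$, where $\T=\R/2\pi\mathbb Z$, and $A=-\Delta$.
\end{itemize}
\end{hypothesis}

The data $(u_0,u_1)\in L^2(D)\times\mathcal D(A)'$ are deterministic. We set
\[
G_sf(t)=\int_s^t\frac{\sin((t-r)A)}Af(r)\,dr,\qquad G=G_0,\qquad z=G\dot W,
\]
\[
m(t)=\cos(tA)u_0+\frac{\sin(tA)}Au_1,\qquad
\tn w=\sup_t\big(\|w(t)\|_{L^2}+\|(1+A)^{-1}\partial_tw(t)\|_{L^2}\big).
\]
The field $z$ is Gaussian and continuous, and we fix a Borel version of $m$. For a function $b(p,y)$, we write $b(u)$ for $p\mapsto b(p,u(p))$ and $b'$ for $\partial_yb$. If $b$ is bounded and Borel, a \emph{solution} is an adapted process, continuous in $L^2(D)$ and defined on some stochastic basis carrying the white noise, such that
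\[
u=m+z+G\,b(u).
\]
It is \emph{strong} if it is adapted to the filtration of the noise.

In case (W) we extend $u$, $m$ and $\dot W$ to odd functions on $\T$, and $b$ by $b(t,-x,y)=-b(t,x,-y)$. Thus in both cases we may work on $\T^d$ with $A=(-\Delta)^{d/2}$.

A \emph{symbol of frequency} $\mu\ge1$ is a bounded real Borel function $g(p,y)$ whose Fourier transform in $y$ is supported in $[-2\mu,2\mu]$ and, if $\mu>1$, vanishes on $(-\mu/2,\mu/2)$. Its derivatives are symbols of the same frequency, and Bernstein's inequalities give
\begin{equation}\label{bern}
\|\partial_y^lg\|_\infty\le(2\mu)^l\|g\|_\infty,\qquad g=\mu^{-1}\tilde g'\quad\text{if }\mu>1,
\end{equation}
where $\tilde g$ is a symbol of frequency $\mu$ with $\|\tilde g\|_\infty\le C\|g\|_\infty$.

Let $P_\mu$, $\mu=1,2,4,\dots$, be even Littlewood--Paley projections in $y$, so that $P_\mu b$ is a symbol of frequency $\mu$. The space $\cC^\alpha$ consists of the Borel families $b(p,\cdot)$ of tempered distributions with
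\[
\|b\|_\alpha=\sup_\mu\mu^\alpha\|P_\mu b\|_\infty<\infty.
\]
Symbols and these norms are invariant under the translation $y\mapsto y+m(p)$, for any Borel function $m$. This is why no estimate will depend on the data.

Fix an even Schwartz probability density $\varphi$ with Fourier support in $[-1,1]$. Let $b^{(\lambda)}$ be the convolution of $b$ in $y$ with $\lambda\varphi(\lambda\,\cdot)$. This operation increases neither $\|\cdot\|_\infty$ nor $\|\cdot\|_\alpha$, and
\begin{equation}\label{moll}
\|b-b^{(\lambda)}\|_{\alpha-\sigma}\le C\lambda^{-\sigma}\|b\|_\alpha,\qquad0\le\sigma\le1.
\end{equation}
In the positive results we may assume $\alpha<0$, and we put
\[
\delta=1+\alpha\in(0,1),\qquad\eps=\delta/20.
\]

\begin{remark}\label{girs}
Let $f$ be progressively measurable on $[0,T]\times D$, with $|f|\le R'$. By Girsanov's theorem \cite[Chapter 10]{DZ}, for every measurable functional $\Psi\ge0$,
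\[
\E\Psi(z+Gf)\le C(R')\,\|\Psi(z)\|_2.
\]
In particular $(z+Gf)(p)$ has a density for almost every $p$. These facts apply to convex combinations of solutions with bounded drifts. The same theorem gives a solution, on some stochastic basis, for every bounded Borel drift.
\end{remark}

\section{Examples}

\subsection{Singular drifts}

Theorem \ref{main} applies to $b(y)=\operatorname{sign}y$, and to $b(y)=\pm|y|^{-\sigma}\operatorname{sign}y$ for $0<\sigma<1$. More generally it applies to $b=-B'$ for every bounded H\"older continuous potential $B$, whatever its exponent. For instance, $B$ may be a periodically extended path of a Brownian bridge.

\subsection{Counterexamples to stability for $\alpha\le-1$}

\begin{proposition}\label{counter}
Take zero initial data, so that the solution with zero drift is $z$.
\begin{itemize}
\item[(i)] There are bounded drifts $b_n(t,x,y)$, smooth in $y$, with $\|b_n\|_{-1}\to0$, whose solutions converge uniformly in probability to $z+\sin t\,\sin x_1$.
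\item[(ii)] If $\alpha<-1$, there are $b_n\in C_c^\infty(\R)$, independent of $(t,x)$, with $\|b_n\|_\alpha\to0$, whose solutions satisfy $\tn{u_n-z}\to\infty$ in probability.
\end{itemize}
\end{proposition}

\begin{proof}
The operator $A$ has $O(1+\lambda)$ eigenvalues below $\lambda$. Expanding in Fourier series gives $\E z(p)^2\le Ct^2$ and $\E|z(p)-z(p')|^2\le C|p-p'|$. By Dudley's bound, $\E\sup_{t\le\ell,\,x}|z|\le C\ell\sqrt{\log(1/\ell)}$ for small $\ell$. Gaussian concentration and the Borel--Cantelli lemma then show that, almost surely,
\[
\sup_x|z(t,x)|\le r(t):=t\log(1/t)\qquad\text{for all small }t.
\]
Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-1,1]$ and $\int\chi=0$.

(i) Choose $0<s_n<t_n\to0$ with $\int_{s_n}^{t_n}dt/r(t)=n$. Put
\[
f_n(t,x)=\frac{1_{(s_n,t_n)}(t)}{n\,r(t)}\sin x_1,\qquad
b_n(t,x,y)=f_n(t,x)\,\chi\Big(\frac{y-Gf_n(t,x)}{r(t)}\Big).
\]
Then $\|b_n\|_{-1}\le C\sup_p\|b_n(p,\cdot)\|_{L^1}\le C/n$. With probability tending to one we have $|z|\le r$ up to time $t_n$, and then $u_n=z+Gf_n$. Finally $Gf_n\to\sin t\,\sin x_1$ uniformly.

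(ii) We may assume $\alpha\ge-2$. Take $1<\sigma<-\alpha$ and $b_n(y)=n^\sigma\chi(ny)$. Since $\|P_\mu b_n\|_\infty\le Cn^\sigma\min(1,\mu^2/n^2)$, we have $\|b_n\|_\alpha\le Cn^{\sigma+\alpha}\to0$. Let $t_n=n^{-(1+\sigma)/2}$. Then $r(t_n)=o(1/n)$, and $|G1|\le t^2/2$. So, with probability tending to one, $u_n=z+n^\sigma G1$ on $[0,t_n]$. At time $t_n$ the velocity of $u_n-z$ has norm at least $cn^\sigma t_n\to\infty$.
\end{proof}

\section{The linear equation with a rough potential}

In this section function spaces are complexified. The definitions and Lemma \ref{lin} are valid for any self-adjoint $A\ge0$. Fix $\vartheta\in[1/3,1/2)$ and put $q=2/(1-2\vartheta)$. In Sections 5 and 6 we take $6(1-2\vartheta)=\eps/2$.

Write an interval of length $\ell\le T$ as $I=(s+\ell,s+2\ell]$, and let $A_\ell=A+\ell^{-1}$. For $t\in I$ define $S(t):L^2\times L^2\to L^2$ by
\[
S(t)(a_0,a_1)=A_\ell^{-1/2}\cos((t-s)A)\,a_0+A_\ell^{1/2}\,\frac{\sin((t-s)A)}A\,a_1.
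\]
Note that $\|A_\ell^{1/2}S(t)\|\le4$. Let $X_I$ be the Hilbert space of functions $a(t)=\sum_{j\in\mathbb Z}\hat a_je^{2\pi ijt/\ell}$ on $I$, with values in $L^2\times L^2$, normed by
\[
\|a\|_{X_I}^2=\sum_j(1+|j|)^{2\vartheta}|\hat a_j|^2.
\]
Define $\cS:X_I\to L^2(I;L^2)$ by $(\cS a)(t)=S(t)a(t)$. For a potential $V(t,x)$ and a source $f(t,x)$ we set
\[
[V]_I=\|\cS^*V\cS\|_{X_I\to X_I},\qquad\{f\}_I=\ell^{-1/2}\|\cS^*f\|_{X_I}.
\]
The \emph{dyadic pieces} of $(s,s+\tau]$ are the intervals $s+(2^{-j}\tau,2^{1-j}\tau]$, $j\ge1$. We write $\pot V$ and $\src f$ for the sums of $[V]_I$ and of $\{f\}_I$ over these pieces.

Since $\|\cS\|\le4\ell$, we have
\begin{equation}\label{triv}
[V]_I\le C\ell^2\|V\|_\infty,\qquad\{f\}_I\le C\ell^{1/2}\|f\|_{L^2(I;L^2)}.
\end{equation}
On $\T^d$ we also have
\begin{equation}\label{triv2}
[V]_I\le C\ell\sup_t\|V(t)\|_{L^2},\qquad\{f\}_I\le C\,[f/(t-s)]_I.
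\end{equation}
The first bound follows from $\mathcal D(A^{1/2})\subset L^4$. The second follows from the identity $t-s=S(t)(0,\ell^{1/2})$.

Let $\cS_n$ be obtained from $\cS$ by keeping the modes $|j|\le n$ and composing with $e^{-A/n}$. Then $\|\cS-\cS_n\|\le Cn^{-1/3}$, so that
\begin{equation}\label{trunc}
[V]_I\le\|\cS_n^*V\cS_n\|+C\mu^{-2}\|V\|_\infty\qquad\text{for }n=\mu^6.
\end{equation}
The operator $\cS_n\cS_n^*$ has the integral kernel
\begin{equation}\label{K}
\cK(p,p')=\sum_{|j|\le n}(1+|j|)^{-2\vartheta}e^{2\pi ij(t-t')/\ell}\;\big(e^{-2A/n}S(t)S(t')^*\big)(x,x').
\end{equation}

\begin{lemma}\label{lin}
Let $V$ be bounded and $f\in L^\infty_tL^2_x$. If $w=G_s(Vw+f)$ on $(s,s+\tau]$, with $\tau\le T$, then
\[
\tn w\le C\exp\big(C\pot V^q\big)\src f.
\]
\end{lemma}

\begin{proof}
Take $s=0$ and $F=Vw+f$. Then $w=\cos(tA)w_0+\frac{\sin(tA)}Aw_1$ and $\partial_tw=-A\sin(tA)w_0+\cos(tA)w_1$, where
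\[
w_0(t)=-\int_0^t\frac{\sin(rA)}AF(r)\,dr,\qquad w_1(t)=\int_0^t\cos(rA)F(r)\,dr.
\]
On a dyadic piece $I=(\ell,2\ell]$ put $a=\ell^{-1/2}(A_\ell^{1/2}w_0,A_\ell^{-1/2}w_1)$. Then $w=\ell^{1/2}\cS a$. Also $\partial_ta$ is the image of $\ell^{-1/2}S(t)^*F$ under the isometry $(c_0,c_1)\mapsto(-c_1,c_0)$.

After rescaling $I$ to unit length, $X_I$ is the Sobolev space $H^\vartheta$. We use three standard facts, valid because $\vartheta<1/2$. Indicators of intervals are uniformly bounded multipliers of $H^\vartheta$. The indicator of an interval of length $\eta$ has norm at most $C\eta^{1/q}$. The space $H^{1-\vartheta}$ embeds in $L^\infty$ and multiplies $H^\vartheta$.

Let $I_0=(t_0,t_1]\subset I$ have length $\eta\ell$, and put $\nu=\{1_{I_0}F\}_I$. By duality, $\nu$ is the rescaled $H^{-\vartheta}$ norm of $1_{I_0}\partial_ta$. Hence $\int_{t_0}^{\,\cdot}1_{I_0}\partial_ta$ has $H^{1-\vartheta}$ norm at most $C\nu$, and
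\[
\sup_{I_0}|a|\le|a(t_0)|+C\nu,\qquad\|1_{I_0}a\|_{X_I}\le C\eta^{1/q}\big(|a(t_0)|+\nu\big).
\]
On the other hand, $\nu\le[V]_I\|1_{I_0}a\|_{X_I}+C\{f\}_I$. We split $I$ into at most $1+C[V]_I^q$ equal parts, so that $\nu$ can be absorbed on each of them. There $\nu\le C\min(1,[V]_I)|a(t_0)|+C\{f\}_I$. It follows that
\[
\sup_I|a|\le\exp\big(C[V]_I+C[V]_I^q\big)\big(|a(\ell)|+C\{f\}_I\big).
\]
For fixed $w_0,w_1$, the quantity
\[
|a|^2=\ell^{-1}\langle A_\ell w_0,w_0\rangle+\langle(1+\ell A)^{-1}w_1,w_1\rangle
\]
decreases with $\ell$. So nothing is lost in passing from one dyadic piece to the next. Moreover $|a(\ell)|\le C\ell\sup_t\|F\|_{L^2}\to0$ as $\ell\to0$. We iterate over all pieces and use $\tn w\le C\sup|a|$.
\end{proof}

\begin{corollary}\label{boot}
On $\T^d$ there are $c,C>0$ with the following property. Suppose that in Lemma \ref{lin} we have $V=V_0+V_1$, where $V_0$ is bounded, $\pot{V_0}\le1$ and $|V_1|\le B|w|$. If $B\src f\le c$, then $\tn w\le C\src f$.
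\end{corollary}

\begin{proof}
Let $t_*$ be the first time at which $B\|w(t)\|_{L^2}=1$. By \eqref{triv2}, $\pot{V_0+1_{t\le t_*}V_1}\le C$. Lemma \ref{lin}, applied with this potential, gives the claimed bound up to time $t_*$. For small $c$ it also shows that $t_*$ is never reached.
\end{proof}

\section{Correlation estimates for Picard iterates}

In this section we work on $(0,\tau]$, where $\tau$ is sufficiently small. No constant depends on $\tau$. Fix $K\ge2$, and choose $N\in[\tau^{-K},2\tau^{-K})$ such that $N\tau$ is a power of two. Let $\cO=(1/N,\tau]\times\T^d$. If $t$ lies in the dyadic piece $(\ell,2\ell]$, we write $\bar t=\ell$.

We partition $\cO$ into \emph{cells} $Q$. A cell is the product of a dyadic piece $(\ell,2\ell]$ with a cube of volume comparable to $\ell$. For $k:\cO^n\to\mathbb C$ we put
\[
\|k\|_*=\sum_{Q_1,\dots,Q_n}|Q_1|\cdots|Q_n|\sup_{Q_1\times\dots\times Q_n}|k|.
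\]
Let $G^N=e^{-A/N}G$, and let $\Gamma$ be the integral operator on $\cO$ with kernel
\[
\Gamma(p,p')=G^N(p,p')/(\bar t\,\bar t').
\]
By Lemma \ref{kernel}(a), $|G^N(p,p')|\le C\log N\,\min(1,\bar t\,|x-x'|^{-d})\,1_{t'<t}$. This majorant in $x-x'$ has integral at most $C\bar t(\log N)^2$, and it changes by a bounded factor over distances $\bar t^{1/d}$. There are $O(\log N)$ dyadic pieces in $\cO$. Therefore
\begin{equation}\label{schur}
\sup_Q\sum_{Q'}|Q'|\sup_{Q\times Q'}|\Gamma|\le C(\log N)^3.
\end{equation}

\subsection{The induction on frequencies}

Fix a constant $C_0$. A \emph{drift of height} $\lambda$ is a sum $\beta=\sum_{M\le\lambda}\beta_M$ over $M=1,2,4,\dots$, where $\beta_M$ is a symbol of frequency $M$ and
\[
\|\beta_M\|_\infty\le C_0\tau^\delta M.
\]
\emph{Fields of height} $\lambda$ are defined recursively. The process $Z=z/\bar t$ is a field. If $Y_1,\dots,Y_j$ are fields and $\beta^1,\dots,\beta^j$ are drifts, all of height $\lambda$, then
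\[
Z+\sum_{i=1}^j\Gamma[\beta^i(Y_i)]
\]
is a field of height $\lambda$. The \emph{complexity} of a field is the number of occurrences of $\Gamma$ in its definition. A convex combination of two fields is again a field.

Put $\rho=\tau^{-\eps/8}$.

\begin{theorem}\label{corr}
Let $Y_1,\dots,Y_n$ be fields of height $N$, and let $g_1,\dots,g_n$ be symbols of frequencies $M_1,\dots,M_n\le N$. For every deterministic Borel $k$ and every $r<\infty$,
\begin{equation}\label{P}
\Big\|\int_{\cO^n}k(p_1,\dots,p_n)\prod_{v=1}^ng_v\big(p_v,Y_v(p_v)\big)\,dp\Big\|_r
\le C\,\|k\|_*\prod_{v=1}^n\rho^8M_v^{-2}\|g_v\|_\infty.
\end{equation}
The constant depends only on $\delta,K,C_0,n,r$ and the complexities.
\end{theorem}

\begin{proof}
We call the integral in \eqref{P} a \emph{monomial}, and the right side without $C$ its \emph{size}. Products and conjugates of monomials are monomials, and sizes multiply. So, in a class of monomials defined by bounds on heights and frequencies, it suffices to bound the modulus of the expectation by $C$ times the size. We normalize $\|g_v\|_\infty=1$.

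Derivatives of fields will be sums of \emph{trees}. A tree is an expression
\[
\mathsf T=\Gamma\big[\psi^e\,\partial_y^l\beta_M(Y)\,\mathsf T_1\cdots\mathsf T_c\big],\qquad c,e,l\ge0,
\]
where $\psi$ is deterministic with $|\psi|\le C$, $Y$ is a field, and the children $\mathsf T_1,\dots,\mathsf T_c$ are trees. Each occurrence of $\Gamma$ is a vertex. For fixed $p$, $\mathsf T(p)$ is a monomial. Inserting $\mathsf T(p_v)$ into the integrand of a monomial also gives a monomial. In both cases, by \eqref{schur} and \eqref{bern}, each vertex contributes to the size a factor of at most $C\tau^\delta\rho^8(\log N)^3M^{l-1}$. There are $O(\log N)$ values of $M$, and $\tau^\delta\le\rho^{-13}$. Hence we may bound a sum over the frequencies by its largest term, if we count
\begin{equation}\label{count}
C\rho^{-4}M^{l-1}\quad\text{for each vertex.}
\end{equation}

Let $\mathrm H(\lambda)$ be the statement that \eqref{P} holds, for all $n$, $r$ and all complexities, when heights and frequencies are at most $\lambda$. It is trivial for $\lambda=\rho^4$. Put $\lambda_-=\lambda/\rho$ and $\lambda_+=\lambda\rho$. We prove that $\mathrm H(\lambda)$ implies $\mathrm H(\lambda_+)$ for $\rho^4\le\lambda\le N$. This is enough, because the number of steps needed to reach $N$ is bounded independently of $\tau$.

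\medskip\noindent\emph{Step 1. Derivatives of fields of height $\lambda_-$.}
Let $\psi$ be deterministic with $|\psi|\le C$. Let $\mathsf D$ be the derivative at $s=0$ under the shift $Z\mapsto Z+s\psi$. We claim that, for $Y$ of height $\lambda_-$ and $j\ge1$,
\begin{equation}\label{der}
\sup_p\|\mathsf D^j(Y-Z)(p)\|_r\le C\rho^{-4}\lambda_-^{j-1}.
\end{equation}
By the chain rule, $\mathsf D^j(Y-Z)$ is a sum of trees in which every vertex has $l=c+e\ge1$, and the exponents $e$ add up to $j$. The number of shapes of these trees depends only on $j$ and the complexity. The numbers $c$ add up to the number of vertices minus one, so the numbers $l-1$ add up to $j-1$. Now \eqref{der} follows from $\mathrm H(\lambda)$ and \eqref{count}.

\medskip\noindent\emph{Step 2. Estimate \eqref{P} for heights $\lambda_-$ and frequencies $M_v\le\lambda_+$.}
Let $\rho_1=\rho^{1/(n+1)}$. By the pigeonhole principle there is $M_*\in[\lambda_-,\lambda]$ such that no $M_v$ lies in $(M_*,\rho_1M_*]$. Call $v$ \emph{low} if $M_v\le M_*$, and \emph{high} otherwise. If all indices are low, $\mathrm H(\lambda)$ applies. Otherwise we apply Lemma \ref{control} to the high points, with $M=M_*$ and $\gamma=\rho^{-2}$. Let $\cE$ be its exceptional set.

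First consider high points in $\cE$. We fix them, bound the high factors by $1$, and apply $\mathrm H(\lambda)$ to the integral over the low points. Integrating over $\cE$ then gives at most
\[
C\|k\|_*\prod_{v\text{ low}}\rho^8M_v^{-2}\prod_{v\text{ high}}(\gamma M_*)^{-2}.
\]
This is acceptable, since $M_v\le\rho^2M_*$ implies $(\gamma M_*)^{-2}\le\rho^8M_v^{-2}$.

Now fix all the points, with the high ones outside $\cE$. We show that, for every $J$,
\begin{equation}\label{decay}
\Big|\E\prod_vg_v\big(p_v,Y_v(p_v)\big)\Big|\le C_J\rho_1^{-J}.
\end{equation}
This will complete the step, because $\int|k|\le\|k\|_*$, and $\rho_1^{-J}\le\prod_vM_v^{-2}$ for large $J$.

Lemma \ref{control} provides a high index $i$ and a control $h$ with $\|h\|_{L^2}\le CM_*$. The function $\psi=Gh/\bar t$ is bounded, $\psi(p_i)=1$, and $|\psi(p_v)|\le\rho^{-2}$ for the other high $v$. Shifting the noise by $sh$ shifts $Z$ by $s\psi$. So we have the Gaussian integration by parts formula $\E[\mathsf DF]=\E[F\,W(h)]$, where $W(h)$ is the Wiener integral of $h$.

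Say that $F$ is \emph{slow of order} $\eta$ if $\|\mathsf D^jF\|_r\le C_{j,r}\,\eta M_*^j$ for all $j\ge0$ and $r<\infty$. Orders multiply under products, and $W(h)$ is slow of order $M_*$. We now omit the points from the notation. By \eqref{der}, $\xi=\mathsf DY_i-1$ is slow of order $\rho^{-4}$. For $v\ne i$ and $j\ge1$, \eqref{der} also gives
\[
M_v\|\mathsf D^jY_v\|_r\le CM_*^j.
\]
For low $v$ this uses $M_v\le M_*$, and for high $v$ it uses $\rho^{-2}M_v\le M_*$. By \eqref{bern} and the chain rule, $\prod_{v\ne i}g_v(Y_v)$ is slow of order $1$.

Write $g_i=M_i^{-1}\tilde g_i'$ as in \eqref{bern}. Then $g_i(Y_i)=M_i^{-1}\mathsf D[\tilde g_i(Y_i)]-g_i(Y_i)\xi$. For any slow $F$ we obtain
\begin{equation}\label{ibp}
\E[g_i(Y_i)F]=\E\Big[\tilde g_i(Y_i)\,\frac{W(h)F-\mathsf DF}{M_i}\Big]-\E[g_i(Y_i)\,\xi F].
\end{equation}
Both terms on the right have the same form as the left side. In each of them the order of the slow factor is smaller by a factor of at least $\rho_1$, since $M_i>\rho_1M_*$. Iterating $J$ times proves \eqref{decay}.

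\medskip\noindent\emph{Step 3. Fields of height $\lambda_+$.}
Given such a field $Y$, let $Y^s$ be obtained by multiplying by $s$ every component $\beta_M$ with $M>\lambda_-$ in its definition. Then $Y^1=Y$, and $Y^0$ has height $\lambda_-$. Let $y_j$ be the $j$-th Taylor coefficient of $Y^s$ at $s=0$.

For $j\ge1$, $y_j$ is a sum of trees with $e=0$ and $l=c$, all of whose fields have height $\lambda_-$. Exactly $j$ vertices have $M>\lambda_-$, and every leaf is one of them. If such a tree has $L$ leaves, then the numbers $c-1$ at its other vertices add up to $L-1$. Therefore
\[
\prod_{\text{vertices}}M^{c-1}\le\lambda_+^{L-1}\lambda_-^{-L}=\rho^{2L}/\lambda_+\le\rho^{2j}/\lambda_+.
\]
There are at least $j$ vertices. By \eqref{count}, $y_j$ contributes to the size a factor of at most $C\rho^{-2j}/\lambda_+$. In particular, Step 2 gives
\begin{equation}\label{yj}
\sup_p\|y_j(p)\|_r\le C\rho^{-2j}/\lambda_+.
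\end{equation}

Let $g$ be a symbol of frequency at most $\lambda_+$ with $|g|\le1$, and let $g_{[j]}$ be the Taylor coefficients of $g(Y^s)$. We claim that, for every $J\ge1$,
\begin{equation}\label{rem}
\sup_p\Big\|Y-\sum_{j<J}y_j\Big\|_r+\sup_p\Big\|g(Y)-\sum_{j<J}g_{[j]}\Big\|_r\le C_{J,r}\,\rho^{-2J}\tau^{-c_1},
\end{equation}
where $c_1$ depends on $K$ and the complexity, but not on $J$.

We argue by induction on the complexity, the case $Y=Z$ being trivial. The bound on the first term follows from \eqref{schur} and from the bound on the second term for the fields out of which $Y$ is built. For the second term, put $\Pi(s)=\sum_{j<J}y_js^j$. Replacing $g(Y)$ by $g(\Pi(1))$ costs at most $2\lambda_+$ times the first term. The Taylor coefficients of $g(\Pi(s))$ of order $j<J$ are the $g_{[j]}$. By \eqref{yj}, \eqref{bern} and the chain rule, $\|\partial_s^Jg(\Pi(s))\|_r\le C\rho^{-2J}$ for $s\in[0,1]$. Taylor's formula proves \eqref{rem}.

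Finally, insert \eqref{rem} into every factor of the monomial. The $g_{[j]}$ are bounded in every $L^r$ by \eqref{yj}. So, for large $J$, the terms that contain a remainder are bounded by $C$ times the size. The other terms are sums of monomials covered by Step 2, in which $g_v$ is replaced by $\partial_y^cg_v\cdot y_{j_1}\cdots y_{j_c}$. Each derivative costs at most $2\lambda_+$, and each $y_j$ gains $C/\lambda_+$. Their total size is therefore at most $C$ times the original one. This proves $\mathrm H(\lambda_+)$.
\end{proof}

\subsection{Consequences for drifts of bounded frequency}

Given a field $Y$ of height $N$, we call \emph{iterate} the process $U$ equal to $\bar tY$ on $\cO$ and to $z$ for $t\le1/N$.

\begin{proposition}\label{op}
Let $U$ be an iterate, $I'$ a dyadic piece of $(0,\tau]$, and $I\supset I'$ an interval of length at most $T$. If $g$ is a symbol of frequency $\mu\le N$ with $|g|\le1$, then for all $r<\infty$
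\[
\big\|[1_{I'}g(U)]_I\big\|_r\le C\tau^{-\eps}\mu^{-2+\eps}\big(|I|/|I'|\big)^2.
\]
\end{proposition}

\begin{proof}
Let $\ell=|I'|$ and $V=1_{I'}g(U)$. If $\mu\ell\le1$, use \eqref{triv}. Otherwise $I'\times\T^d\subset\cO$, and on this set $V$ is a symbol of frequency $\mu\ell$ evaluated at $Y$.

We use \eqref{trunc}. By \eqref{K}, Lemma \ref{kernel}(b) and the choice of $\vartheta$,
\[
|\cK(p,p')|\le C\mu^{2\eps/3}\min\big(1,|I|\,|x-x'|^{-d}\big).
\]
The operator $\cS_n^*V\cS_n$ is self-adjoint. So for even $j$, with $p_{j+1}=p_1$,
\[
\|\cS_n^*V\cS_n\|^j\le\operatorname{Tr}(\cS_n^*V\cS_n)^j=\int_{(I'\times\T^d)^j}\prod_{v=1}^j\cK(p_v,p_{v+1})V(p_v)\,dp.
\]
This is a monomial. To estimate its kernel $k$, we bound one factor $\cK$ by its supremum and sum the others along the resulting path. Since $|I|\ge1/\mu$, we get $\|k\|_*\le\mu\,(C\mu^{3\eps/4}\ell|I|)^j$. Theorem \ref{corr} gives
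\[
\E\|\cS_n^*V\cS_n\|^j\le C\mu\,\big(\tau^{-\eps}\mu^{-2+3\eps/4}|I|/\ell\big)^j.
\]
It remains to take $j\ge\max(r,4/\eps)$.
\end{proof}

\begin{proposition}\label{picard}
Let $R,K_0,J\ge1$. Let $b$ and $h$ have Fourier support in $[-\tau^{-K_0},\tau^{-K_0}]$ in the variable $y$, with $\|b\|_\alpha,\|h\|_\alpha\le R$. Let $u=z+Gb(u)$ on $(0,\tau]$. Then there is an iterate $U$ such that, with probability at least $1-C\tau^J$,
\[
\sup_t\|u(t)-U(t)\|_{L^2}\le\tau^J\qquad\text{and}\qquad\pot{h'(u)}\le\tfrac12.
\]
The exponent $K\ge K_0+1$ and the complexity of $U$ depend only on $\delta,K_0,J$.
\end{proposition}

\begin{proof}
Put $\lambda=\tau^{-K_0}$, so that $|\partial_y^lb|+|\partial_y^lh|\le C\lambda^{l+1}$. For any iterate $U$, Proposition \ref{op} and \eqref{triv} give
\begin{equation}\label{small}
\big\|\pot{h'(U)}\big\|_r\le C\sum_{\ell<\tau}\sum_\mu\mu^{2-\delta}\min\big(\ell^2,\tau^{-\eps}\mu^{-2+\eps}\big)\le C\tau^{\delta/2},
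\end{equation}
where both sums are dyadic. The same bound holds for $b$.

The function $\beta(p,y)=\bar t\,b(p,\bar ty)$ satisfies $|P_M\beta|\le C\bar t(M/\bar t)^{1-\delta}\le C\tau^\delta M$. So it is a drift of height $N$. The fields $Y_0=Z$, $Y_{i+1}=Z+\Gamma[\beta(Y_i)]$ correspond to the iterates
\[
U_0=z,\qquad U_{i+1}=z+G^N[1_{t>1/N}\,b(U_i)].
\]
We have $Y_1-Y_0=\Gamma[\beta(Z)]$ and
\[
Y_{i+1}-Y_i=\int_0^1\Gamma\big[\beta'(\theta Y_i+(1-\theta)Y_{i-1})\,(Y_i-Y_{i-1})\big]\,d\theta.
\]
Thus $Y_i-Y_{i-1}$ is an average of sums of trees with $i$ vertices, each with $l\le1$. By Theorem \ref{corr} and \eqref{count}, $\sup_p\|(Y_i-Y_{i-1})(p)\|_2\le C_i\rho^{-4i}$.

Put $U=U_i$, $\tilde U=z+Gb(U)$ and $e=\sup_t\|\tilde U-U\|_{L^2}$. Since $\|A^{-1}(1-e^{-A/N})\|\le1/N$, we have
\[
e\le C\lambda/N+C\lambda^2\|U_i-U_{i-1}\|_{L^2(\cO)}.
\]
Choose $K$ and $i$ so large that $\E e\le C\tau^{2J}\lambda^{-6}$. By Markov's inequality and \eqref{small} with $r$ large, we have with probability at least $1-C\tau^J$
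\[
e\le\tau^J\lambda^{-6},\qquad\pot{b'(U)}\le\tfrac14,\qquad\pot{h'(U)}\le\tfrac14.
\]
The difference $w=u-\tilde U$ solves $w=G(V_0w+V_1w+f)$, where
\[
V_0=b'(\tilde U),\qquad|V_1|\le C\lambda^3|w|,\qquad f=b(\tilde U)-b(U).
\]
On the event above, \eqref{triv} and \eqref{triv2} give $\pot{V_0}\le\frac14+C\lambda^3e\le1$ and $\src f\le C\lambda^2e$. Corollary \ref{boot} yields $\sup_t\|u-U\|_{L^2}\le C\tau^J\lambda^{-4}$. The bound on $\pot{h'(u)}$ then follows from \eqref{triv2}.
\end{proof}

\section{Strong well-posedness for the wave and plate equations}

We first remove the restriction on the frequencies of the drift.

\begin{proposition}\label{unif}
Let $u^1,u^2$ be solutions on the same stochastic basis and with the same noise. Suppose that their drifts $b^1,b^2$ are bounded and Borel, with $\|b^i\|_\alpha\le R$. Let $v=\theta u^1+(1-\theta)u^2$, $\theta\in[0,1]$. Then on $(0,T]$, for every bounded Borel $h$,
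\[
\E\pot{h(v)}\le C\|h\|_{-2+\delta/2},\qquad\E\src{h(v)}\le C\|h\|_{-1+\delta/2}.
\]
The constant depends only on $\alpha$, $R$ and $T$.
\end{proposition}

\begin{proof}
Fix $R'$. Let $\mathcal U$ be the class of all $v$ as in the statement, with arbitrary data and stochastic basis, for which in addition $\|b^i\|_\infty\le R'$. Call $I\subset(0,T]$ \emph{admissible} if $|I|\le\inf I$. Define
\[
\Xi=1+\sup\ \mu^{2-5\eps}\,\E[g(v)]_I,
\]
where the supremum is over $v\in\mathcal U$, admissible $I$, dyadic $\mu$, and symbols $g$ of frequency $\mu$ with $|g|\le1$. Constants denoted by $C$ will not depend on $R'$.

Let $(s,s+\tau]\subset(0,T]$. Its dyadic pieces are admissible. By \eqref{triv} and \eqref{triv2}, and since $5\eps=\delta/4$,
\begin{align*}
\E\pot{g(v)}&\le C\Xi\sum_\ell\min(\ell^2,\mu^{-2+\delta/4})\le C\Xi\,\mu^{-2+\delta/4}\log(2\mu),\\
\E\src{g(v)}&\le C\Xi\sum_\ell\ell^{-1}\min(\ell^2,\mu^{-2+\delta/4})\le C\Xi\,\mu^{-1+\delta/8}.
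\end{align*}
For bounded $h$, the series $\sum_\mu P_\mu h(v)$ converges to $h(v)$ boundedly and almost everywhere, by Remark \ref{girs}. Both seminorms are lower semicontinuous under such convergence. Hence, on $(s,s+\tau]$,
\begin{equation}\label{withXi}
\E\pot{h(v)}\le C\Xi\|h\|_{-2+\delta/2},\qquad\E\src{h(v)}\le C\Xi\|h\|_{-1+\delta/2}.
\end{equation}

It remains to show that $\Xi\le C$. By \eqref{triv} we need only consider large $\mu$ and $|I|\ge1/\mu$. Split $I$ into $\lceil|I|\mu^\eps\rceil\le C\mu^\eps$ equal intervals $I'$. Write one of them as $I'=(s+\tau/2,s+\tau]$. Then $s\ge0$ and $\mu^{-1}\le\tau\le2\mu^{-\eps}$.

We shall apply Section 5 on $(s,s+\tau]$, conditionally on $\mathcal F_s$. This is legitimate because the free evolution of the state at time $s$ is independent of $G_s\dot W$, and it can be absorbed into drifts and symbols by a translation in $y$.

\medskip\noindent\emph{Step 1. $\Xi$ is finite.}
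Proposition \ref{op} with $Y=Z$ and $K=2/\eps$ gives $\|[1_{I'}g(m+z)]_I\|_2\le C\mu^{-2+4\eps}$. We sum over $I'$ and use Remark \ref{girs}. This gives $\Xi\le C(R')<\infty$.

\medskip\noindent\emph{Step 2. Comparison with a smooth drift.}
Put $\lambda_1=\mu^{\lceil6/\delta\rceil}$ and $\lambda_0=\lambda_1^{\lceil10/\delta\rceil}$. Both are bounded by a fixed power of $1/\tau$. Let $(u,b)$ be one of the pairs $(u^i,b^i)$, and let $\bar b=b^{(\lambda_0)}$. Let $\bar u$ equal $u$ up to time $s$ and solve the equation with drift $\bar b$ afterwards. The drift of $\bar u$ obeys the same bounds $R,R'$. So all convex combinations of $u$ and $\bar u$ belong to $\mathcal U$.

Split $\bar b=h_0+h_1$, with $h_0=\sum_{\nu\le\lambda_1}P_\nu\bar b$. Then $w=u-\bar u$ solves $w=G_s(V_0w+V_1w+f)$, where
\[
V_0=h_0'(\bar u)+\int_0^1h_1'(\bar u+\sigma w)\,d\sigma,\qquad|V_1|\le C\lambda_1^3|w|,\qquad f=(b-\bar b)(u).
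\]
By \eqref{withXi} and \eqref{moll},
\[
\int_0^1\E\pot{h_1'(\bar u+\sigma w)}\,d\sigma\le C\Xi\lambda_1^{-\delta/2}\le C\Xi\mu^{-3},\qquad
\E\src f\le C\Xi\lambda_0^{-\delta/2}\le C\Xi\lambda_1^{-5}.
\]
Apply Proposition \ref{picard} to $\bar b$ and $h_0$, with $J$ so large that $\tau^J\le\mu^{-3}$. It gives an iterate, to which we add the free evolution from time $s$; call the sum $U$. Outside an event of probability at most $C\Xi\mu^{-3}$ we have
\[
\sup_t\|\bar u-U\|_{L^2}\le\mu^{-3},\qquad\pot{V_0}\le1,\qquad\src f\le\lambda_1^{-4}.
\]
Corollary \ref{boot} then gives $\sup_t\|u-U\|_{L^2}\le2\mu^{-3}$ on $(s,s+\tau]$.

\medskip\noindent\emph{Step 3. Absorption.}
We apply Step 2 to $u^1$ and to $u^2$, and put $U^\theta=\theta U^1+(1-\theta)U^2$. Up to an $\mathcal F_s$-measurable translation, this is again an iterate. Outside the two exceptional events, \eqref{triv2} and \eqref{bern} give $[1_{I'}(g(v)-g(U^\theta))]_I\le C\mu^{-2}$. On the exceptional events we use \eqref{triv}. With Proposition \ref{op} we obtain
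\[
\E[1_{I'}g(v)]_I\le C\mu^{-2+4\eps}+C\Xi\mu^{-3}.
\]
Summing over $I'$ gives $\mu^{2-5\eps}\,\E[g(v)]_I\le C+C\Xi/\mu$. Hence $\Xi\le C+\Xi/2$, and Step 1 allows us to conclude that $\Xi\le C$.
\end{proof}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, let $\alpha\in(-1,0)$, and fix any initial condition.
\begin{itemize}
\item[(i)] Let $u^1,u^2$ be solutions on the same stochastic basis and with the same noise. Suppose that their drifts are bounded and Borel, with $\|b^i\|_\alpha\le R$. Then \eqref{stab} holds, with $q=q(\alpha)$ and $C=C(\alpha,R,T)$.
\item[(ii)] For every bounded Borel drift, pathwise uniqueness holds and there is a strong solution.
\item[(iii)] For every $b\in\cC^\alpha$ there is a unique process $u$ with the following property. Let $b_n$ be bounded Borel drifts with $\|b_n-b\|_{\alpha'}\to0$ for some $\alpha'\in(-1,\alpha]$, and let $u_n$ be their solutions. Then $\tn{u_n-u}\to0$ in probability.

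The process $u$ is adapted to the noise, and \eqref{stab} extends to such processes. If the $b_n$ are continuous in $y$, then also
\begin{equation}\label{reg}
\E\,\tn{u-m-z-G\,b_n(u)}\le C\|b-b_n\|_{\alpha'}\longrightarrow0.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $h=(b^1)^{(\lambda)}$. The difference $w=u^1-u^2$ solves $w=G(Vw+f)$, with
\[
V=\int_0^1h'(u^2+\theta w)\,d\theta,\qquad f=(b^1-h)(u^1)+(h-b^2)(u^2).
\]
By Proposition \ref{unif} and \eqref{moll}, $\E\pot V\le C$ and $\E\src f\le C(\|b^1-b^2\|_\alpha+\lambda^{-\delta/2})$. Lemma \ref{lin} and Markov's inequality give
\[
\P\Big(\tn w>e^{C\Theta^q}\big(\|b^1-b^2\|_\alpha+\lambda^{-\delta/2}\big)\Big)\le C/\Theta.
\]
Now let $\lambda\to\infty$.

(ii) For uniqueness, take $b^1=b^2$ in (i) and let $\Theta\to\infty$. A solution exists on some basis by Remark \ref{girs}. By (i) and \eqref{moll} it is the limit of the strong solutions with the Lipschitz drifts $b^{(\lambda)}$. So it is strong.

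(iii) Approximating sequences exist by \eqref{moll}. By (i) with $\alpha'$ in place of $\alpha$, the sequence $(u_n)$ is Cauchy in probability. Interlacing two sequences shows that the limit does not depend on the approximation. To extend \eqref{stab}, apply (i) to $(b^1)^{(\lambda)}$ and $(b^2)^{(\lambda)}$ and let $\lambda\to\infty$. Finally, Lemma \ref{lin} with $V=0$ and Proposition \ref{unif} give
\[
\E\,\tn{u_j-m-z-Gb_n(u_j)}=\E\,\tn{G(b_j-b_n)(u_j)}\le C\|b_j-b_n\|_{\alpha'}.
\]
Letting $j\to\infty$ and using Fatou's lemma, we obtain \eqref{reg}.
\end{proof}

\section{Strong uniqueness for the clamped plate}

Let $D\subset\R^2$ be a bounded smooth domain. Let $A$ be the square root of $\Delta^2$ with domain $H^4\cap H_0^2$, as in \cite[Section 3.2]{MP}. Then $\mathcal D(A)=H_0^2(D)$ and $\|Aw\|_{L^2}=\|\Delta w\|_{L^2}$. Solutions are defined as in Section 2, and Remark \ref{girs} remains valid.

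Write $\mathrm d(x)$ for the distance to $\partial D$. The Hardy--Rellich inequality $\|w/\mathrm d^2\|_{L^2}\le C\|Aw\|_{L^2}$, interpolation with $L^2$, and Sobolev embedding give
\begin{equation}\label{hardy}
\|w/\mathrm d\|_{L^2}\le C\|A^{1/2}w\|_{L^2},\qquad\|w\|_\infty\le C_\sigma\|A^{1/2+\sigma}w\|_{L^2}\quad(\sigma>0).
\end{equation}
For bounded drifts, any gain of more than one derivative is enough, and it can be obtained from second moments. We use Section 4 with $6(1-2\vartheta)=0.04$.

\begin{lemma}\label{two}
Let $I=(\ell,2\ell]\subset(0,T]$, and let $g$ be a symbol of frequency $\mu$ with $|g|\le1$. Then $\|[g(z)]_I\|_2\le C\mu^{-1.08}$.
\end{lemma}

\begin{proof}
By \eqref{triv} we may assume $\mu>1$ and $\ell\ge\mu^{-0.6}$. By the first inequality in \eqref{hardy}, the layer $\{\mathrm d\le\mu^{-0.54}\}$ contributes at most $C\mu^{-1.08}$. Let $V$ be the restriction of $g(z)$ to the rest of $I\times D$. The second inequality in \eqref{hardy} and \eqref{K} give $|\cK|\le C\mu^{0.05}$ for $n=\mu^6$. We bound the operator norm in \eqref{trunc} by the Hilbert--Schmidt norm:
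\begin{equation}\label{hs}
\E\|\cS_n^*V\cS_n\|^2\le C\mu^{0.1}\iint\big|\E[V(p)V(p')]\big|\,dp\,dp'.
\end{equation}

Fix $p=(t,x)$ outside the layer. Let $(\eta,r)$ be one of the two pairs
\[
(\mu^{-0.9},\mu^{-0.54}),\qquad(\mu^{-0.6},\mu^{-0.69}).
\]
Take a smooth bump $e$ supported in the ball of radius $r$ about $x$, with $e(x)=1$, $\|e\|_{L^2}\le Cr$ and $\|Ae\|_{L^2}\le C/r$. Take $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, and put
\[
\phi(t')=\chi\big((t'-t)/\eta\big)\cos\big((t'-t)A\big)e,\qquad h=(\partial_{t'}^2+A^2)\phi.
\]
Then $\phi=Gh$, $\phi(p)=1$, and $\|h\|_{L^2}\le C(\eta^{-1/2}r^{-1}+\eta^{-3/2}r)\le C\mu^{0.99}$.

Suppose that $|\phi(p')|\le\mu^{-0.01}$ for one of the two pairs. Under the shift of the noise by $h$, the variable $V(p')$ is then slow of order $1$, with $M_*=\mu^{0.99}$. Iterating \eqref{ibp}, now with $\xi=0$, gives $|\E[V(p)V(p')]|\le C\mu^{-3}$.

For the remaining $p'$, the first pair forces $|t'-t|\le\mu^{-0.9}$. For the second pair we have $\|\phi(t')\|_{L^2}\le C\mu^{-0.69}$. By Chebyshev's inequality, for each $t'$ the point $x'$ lies in a set of area at most $C\mu^{-1.36}$. So \eqref{hs} is at most $C\mu^{0.1-0.9-1.36}=C\mu^{-2.16}$.
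\end{proof}

\begin{theorem}\label{clamped}
The clamped plate equation with a bounded Borel drift $b(t,x,y)$ has a pathwise unique strong solution, for every initial condition in $L^2(D)\times H^{-2}(D)$.
\end{theorem}

\begin{proof}
Let $u^1,u^2$ be two solutions with the same data and noise. Define $w$, $V$ and $f$ as in the proof of Theorem \ref{main}(i), with $h=b^{(\lambda)}$. By Lemma \ref{two}, \eqref{triv} and Remark \ref{girs},
\[
\E\pot V\le C\sum_{\ell,\mu}\mu\min(\ell^2,\mu^{-1.08})\le C,
\]
uniformly in $\lambda$. Since $u^i(p)$ has a density for almost every $p$, we have $f\to0$ in $L^2(\Omega\times(0,T)\times D)$ as $\lambda\to\infty$. By \eqref{triv}, $\src f\to0$ in probability, and Lemma \ref{lin} gives $w=0$. Strong existence follows from Remark \ref{girs} and the Yamada--Watanabe theorem for mild solutions \cite{On}.
\end{proof}

\appendix
\section{Appendix: kernel bounds and controls of small energy}

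\subsection{Kernel bounds on the torus}

Put $\omega_\ell(x)=\min(1,\ell|x|^{-d})$ for $x\in[-\pi,\pi]^d$. For $\zeta=r-it$ with $r>0$, let $E_\zeta$ be the convolution kernel of $e^{-\zeta A}$. We claim that
\begin{equation}\label{Ez}
|E_\zeta(x)|\le C(1+r^{-1})\,\omega_{|\zeta|}(x).
\end{equation}
Summing the Fourier series gives $|E_\zeta|\le C(1+r^{-1})$, so we may assume $|\zeta|\le c|x|^d$. For $d=1$ we have $2\pi E_\zeta(x)=\sinh\zeta/(\cosh\zeta-\cos x)$. Hence $|E_\zeta(x)|\le C|\zeta|/x^2\le C/|x|$, which implies \eqref{Ez}. For $d=2$, Poisson summation gives
\[
|E_\zeta(x)|\le\frac1{4\pi|\zeta|}\sum_{j\in\mathbb Z^2}\exp\Big(-\frac{r|x+2\pi j|^2}{4|\zeta|^2}\Big).
\]
The terms with $j\ne0$ add up to at most $C|\zeta|^2/r$. Therefore, for all $\zeta$ and $x$,
\begin{equation}\label{Ez2}
r|E_\zeta(x)|\le C\min\Big(\frac r{|\zeta|},\frac{|\zeta|}{|x|^2}\Big)+C|\zeta|,
\end{equation}
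which again implies \eqref{Ez}.

\begin{lemma}\label{kernel}
Let $n\ge1$ and $1/n\le\ell\le T$. The kernels of the following operators are bounded by $C\log(2n)\,\omega_\ell$:
\begin{itemize}
\item[(a)] $e^{-A/n}A^{-1}\sin(tA)$, for $0\le t\le2\ell$;
\item[(b)] $e^{-2A/n}S(t)S(t')^*$, for $t,t'\in I$ and $|I|=\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{Ez} to the identity
\[
e^{-A/n}\frac{\sin(tA)}A=\int_{1/n}^\ell\sin(tA)e^{-rA}\,dr+\int_0^t\cos(\sigma A)e^{-\ell A}\,d\sigma.
\]
For (b), note that $A_\ell A^{-1}\sin(tA)=\sin(tA)+\ell^{-1}\int_0^t\cos(\sigma A)\,d\sigma$. So $A_\ell S(t)S(t')^*$ is the integral of $e^{i\sigma A}$ against a measure on $[-4\ell,4\ell]$ of bounded total variation. Also $A_\ell^{-1}=\int_0^\infty e^{-r/\ell}e^{-rA}\,dr$. By \eqref{Ez}, the kernel is at most
\[
C\omega_\ell\int_0^\infty e^{-r/\ell}\Big(1+\frac r\ell\Big)\Big(1+\frac1{r+2/n}\Big)dr\le C\log(2n)\,\omega_\ell.\qedhere
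\]
\end{proof}

\subsection{Controls that separate points}

We use the notation of Section 5.

\begin{lemma}\label{control}
Let $\tau$ be small, $n\ge1$, $M\ge1$ and $\sqrt\tau\le\gamma\le1$. There is a Borel set $\cE\subset\cO^n$ such that, for all cells $Q_1,\dots,Q_n$,
\[
|\cE\cap(Q_1\times\dots\times Q_n)|\le C_n(\gamma M)^{-2n}|Q_1|\cdots|Q_n|,
\]
and which has the following property. If $(p_1,\dots,p_n)\notin\cE$, there are an index $i$ and a function $h$, odd in $x$ in case (W), with $\|h\|_{L^2}\le CM$, such that $\psi=Gh/\bar t$ satisfies
\[
\psi(p_i)=1,\qquad|\psi(p_j)|\le\gamma\quad(j\ne i),\qquad|\psi|\le C.
\]
\end{lemma}

\begin{proof}
Call two points \emph{comparable} if their values of $\bar t$ differ by at most a factor $2$. Given $i$, put $\ell=\bar t_i$ and $r=\ell/M^2$. We shall find a bounded solution $\Phi$ of the free equation, odd in case (W), such that
\[
\Phi(p_i)=1,\qquad\|\Phi(t)\|_{L^2}\le Cr^{1/2},\qquad\|\partial_t\Phi(t)\|_{L^2}\le Cr^{-1/2},
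\]
and such that $|\Phi(p_j)|\le\gamma/2$ at the other points comparable to $p_i$.

Given $\Phi$, take a smooth $0\le\chi\le1$, equal to $1$ on $[1,2]$ and supported in $(1/2,4)$. Put $\phi=\ell\chi(t/\ell)\Phi$ and
\[
h=(\partial_t^2+A^2)\phi=2\chi'(t/\ell)\partial_t\Phi+\ell^{-1}\chi''(t/\ell)\Phi.
\]
Then $Gh=\phi$ and $\|h\|_{L^2}\le CM$. Since $\phi$ vanishes at points not comparable to $p_i$, the function $\psi$ has the required properties.

\medskip\noindent\emph{Case (P).}
Take $\Phi(t,x)=\operatorname{Re}E_\zeta(x-x_i)/E_r(0)$, where $\zeta$ has real part $r$ and imaginary part $t_i-t$. Since $E_r(0)\asymp1/r$, Parseval's identity gives the $L^2$ bounds, and $|\Phi|\le1$. In \eqref{Ez2} we have $C|\zeta|\le C\tau\le\gamma/4$. So $|\Phi(p_j)|>\gamma/2$ at a comparable point implies
\[
|t_j-t_i|\le\frac{C\min(\bar t_i,\bar t_j)}{\gamma M^2},\qquad|x_j-x_i|^2\le\frac{C\min(\bar t_i,\bar t_j)}{\gamma^2M^2}.
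\]
Join two comparable points by an edge when these inequalities hold. Let $\cE$ be the set of configurations whose graph has no isolated vertex. Outside $\cE$ we choose an isolated $i$.

A graph without isolated vertices has a spanning forest with at least $n/2$ edges. Fix the forest and integrate starting from its leaves. Each edge confines one point to a fraction at most $C\gamma^{-3}M^{-4}$ of its cell. Summing over the forests gives the bound on $\cE$.

\medskip\noindent\emph{Case (W).}
Consider the $2n$ characteristic coordinates $t_j\pm x_j\in\T$. Join two of them by an edge if they belong to the same point or to comparable points $p_i,p_j$, and their distance is at most $2\min(\bar t_i,\bar t_j)/M^2$. Let $\cE$ be the set of configurations in which no coordinate is isolated.

On a cell, the two coordinates range over arcs of length at most $C\bar t$, and the change of variables has constant Jacobian. A spanning forest now has at least $n$ edges, and each gives a factor $CM^{-2}$. This proves the bound on $\cE$.

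Outside $\cE$, some point $p_i$ has an isolated coordinate. Let $F$ be a smooth bump on $\T$ of radius $r$, centred at that coordinate and equal to $1$ there. Then $\Phi=\pm[F(t+x)-F(t-x)]$, with the appropriate sign, is odd, equals $1$ at $p_i$, and vanishes at the other comparable points.
\end{proof}

\end{document}
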